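# The Morse–Novikov theory of 4-manifolds up to blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the minimum number of zeros of a Morse closed 1-form in a given cohomology class on a sufficiently blown-up closed smooth 4-manifold. The answer involves only the Euler characteristic and a noncommutative localization of the group ring, and the fundamental group is arbitrary. As consequences we obtain 4-dimensional versions of Stallings' fibration theorem and of Farber's sharpness theorem, and an explicit formula for Kähler surfaces.

## 1. Introduction

We first recall what is known about the sharpness of the Novikov inequalities.

Let $M$ be a closed connected manifold with fundamental group $\pi$, and let $\xi:\pi\to\mathbb R$ be a non-zero homomorphism. A *Morse form* is a closed 1-form $\omega$ with non-degenerate zeros, and $c_i(\omega)$ denotes the number of zeros of index $i$. The *Morse–Novikov number* $\mathcal{MN}(M,\xi)$ is the least number of zeros of a Morse form in the class $\xi$. For integral $\xi$ these forms are the differentials of circle-valued Morse functions.

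The Novikov inequalities bound the $c_i(\omega)$ from below by homology. Farber and Ranicki [FR] generalized them by constructing a chain complex with $c_i(\omega)$ generators in degree $i$ over a Cohn localization of $\mathbb Z[\pi]$.

In dimension at least 6 there are converses. Farber [F1] proved that the Novikov inequalities are sharp for $\pi=\mathbb Z$, and Latour [L] and Pajitnov [P] treated general groups under finite presentability hypotheses. In dimension 3, Stallings [St] proved that an irreducible orientable manifold fibres in an integral class $\xi$ exactly when $\ker\xi$ is finitely generated.

In dimension 4 the handle cancellation behind the high-dimensional theorems breaks down. Here

$$\sum_i c_i(\omega)=\chi(M)+2c_1(\omega)+2c_3(\omega),\tag{1}$$

and the analogue of a fibration is a *perfect* form, one whose zeros all have index 2. Battista and Martelli [BM] constructed such forms on certain hyperbolic 4-manifolds. We know of no general existence theorem.

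Let $\Sigma_\xi$ be the set of square matrices $1-B$ over $\mathbb Z[\pi]$ such that the entries of $B$ are supported on $\{\xi<0\}$, and put
$$\Lambda_\xi=\Sigma_\xi^{-1}\mathbb Z[\pi].$$
This is the extension to real classes of the localization of [FR]; see [F2]. Let $I\subset\mathbb Z[\pi]$ be the augmentation ideal. The *generating number* $\nu(\xi)$ is the least $n$ for which there are group elements $h_0,\dots,h_n\in\pi$ such that $h_0-1,\dots,h_n-1$ generate the module $\Lambda_\xi\otimes_{\mathbb Z[\pi]}I$.

**Main Theorem.** *Let $X$ be a closed connected oriented smooth 4-manifold with fundamental group $\pi$, and let $\xi:\pi\to\mathbb R$ be non-zero.*

*(i) Every Morse form on $X$ in the class $\xi$ has $c_1\ge\nu(\xi)$ and $c_3\ge\nu(-\xi)$.*

*(ii) For all sufficiently large $k$, the blow-up $M=X\#k\overline{\mathbb{CP}}{}^2$ has a Morse form in the class $\xi$ with*
$$c_0=c_4=0,\qquad c_1=\nu(\xi),\qquad c_3=\nu(-\xi).$$
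*Consequently*
$$\mathcal{MN}(M,\xi)=\chi(M)+2\nu(\xi)+2\nu(-\xi).$$
*The same holds with $\mathbb{CP}^2$ in place of $\overline{\mathbb{CP}}{}^2$.*

*(iii) Suppose that $X$ has a handle decomposition with $a$ 1-handles and $b$ 3-handles, and let $k\ge a+b$. Then the conclusions of (ii) hold for every non-zero class on every connected finite cover $M$ of $X\#k(S^2\times S^2)$.*

The finite presentability and torsion obstructions of the high-dimensional theory play no part. Since blowing up preserves the existence of complex, Kähler and symplectic structures, (ii) applies within each of these classes.

By Lemma 2.3 below, $\nu(\xi)=0$ exactly when $-\xi$ lies in the Bieri–Neumann–Strebel invariant $\Sigma^1(\pi)$. For integral $\xi$, both $\xi$ and $-\xi$ lie in $\Sigma^1(\pi)$ exactly when $\ker\xi$ is finitely generated [BNS]. Thus the Main Theorem gives:

**Corollary 1 (Stallings' theorem in dimension 4).** *A non-zero class $\xi$ is represented by a perfect Morse form on some blow-up of $X$ if and only if $\pm\xi\in\Sigma^1(\pi)$. An integral class is represented by a perfect circle-valued Morse function on some blow-up if and only if its kernel is finitely generated.*

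In particular, for $\pi=\mathbb Z$ the Novikov inequalities are attained after blowing up. This is Farber's theorem in dimension 4.

Kielak [K] proved that an infinite finitely generated virtually RFRS group has a finite index subgroup mapping onto $\mathbb Z$ with finitely generated kernel if and only if its first $L^2$-Betti number vanishes. Combining this with (i) and (iii) gives:

**Corollary 2.** *Let $\pi$ be infinite and virtually RFRS, and let $k\ge a+b$. Then $X\#k(S^2\times S^2)$ has a finite cover with a perfect circle-valued Morse function if and only if $b_1^{(2)}(\pi)=0$.*

For Kähler surfaces the generating number can be computed in every class.

**Corollary 3.** *Let $X$ be a compact Kähler surface, $\xi\ne0$, and $M$ a blow-up of $X$ at sufficiently many points. Suppose that $\xi$ is pulled back by a holomorphic map with connected fibres onto a curve of genus $g\ge1$, having $r$ multiple fibres. Then*
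$$\mathcal{MN}(M,\xi)=\chi(M)+4(2g-2+r).$$
*If there is no such map, then $\mathcal{MN}(M,\xi)=\chi(M)$.*

We do not determine $\mathcal{MN}(X,\xi)$ for $X$ itself, nor the least admissible $k$. The blow-ups should not be expected to be removable. If the exotic 4-spheres announced by OpenAI have the properties claimed for them, their connected sums with $S^1\times S^3$ do not fibre [V, Corollary 39], although $\chi=\nu(\pm\xi)=0$. Nothing below depends on that announcement.

Several ingredients come from earlier work. Proposition 2.2 is a relative form of Sikorav's theorem [Si]. Non-abelian lower bounds related to (i) were obtained by Barraud, Gadbled, Golovko and Lê [BGGL], and by Cooper and Tillmann [CT]. The Kirby moves of section 4 are standard [GS], and recovering high-dimensional theorems in dimension 4 by stabilization is the method of Wall and of Cappell and Shaneson [CS]. The new result is the exact realization in (ii) and (iii).

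Part (i) is proved in section 3. Parts (ii) and (iii) are proved in sections 4 and 5. We convert the relations defining $\nu(\pm\xi)$ into attaching circles of 2-handles, and then cancel each such handle against the highest 1-handle that it crosses.

## 2. The generating number

This section translates the definition of $\nu(\xi)$ into a connectivity condition. Let $S$ be any finite generating family of $\pi$.

**Definition 2.1.** A subgroup $H\le\pi$ is *$\xi$-full* if the elements $h-1$ $(h\in H)$ generate $\Lambda_\xi\otimes I$. For $r\in\mathbb R$, let $\Gamma_r(H)$ be the graph with vertex set $\pi/H$ and with an edge from $gH$ to $gsH$ for each $s\in S$ and each $g\in\pi$ with $\xi(g)\le r$.

Thus $\nu(\xi)+1$ is the least number of generators of a $\xi$-full subgroup.

**Proposition 2.2.** *The following are equivalent:*

*(i) $H$ is $\xi$-full;*

*(ii) for some $\varepsilon>0$ and all $s\in S$, the vertices $H$ and $sH$ lie in the same component of $\Gamma_{-\varepsilon}(H)$;*

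*(iii) $\Gamma_r(H)$ is connected for every $r$.*

*These conditions imply $\xi(H)\neq0$.*

*Proof.* The module
$$J=I\Big/\sum_{h\in H}\mathbb Z[\pi](h-1)=\ker\big(\mathbb Z[\pi/H]\to\mathbb Z\big)$$
is generated by the elements $j_s=sH-H$. By right exactness, (i) says that $\Lambda_\xi\otimes J=0$.

The element $gj_s$ is the boundary of the edge from $gH$ to $gsH$. So (ii) says that the column vector $j=(j_s)$ satisfies $(1-B)j=0$ for some $1-B\in\Sigma_\xi$. Hence (ii) implies (i).

Assume (i). Let $\widehat\Lambda$ be the Novikov ring of formal sums $\sum n_gg$ having only finitely many terms above each level of $\xi$. It inverts $\Sigma_\xi$, so $\widehat\Lambda\otimes J=0$. Each basis vector $e_s\in\widehat\Lambda^S$ is therefore a finite sum $\sum\lambda_i\rho_i$, where $\lambda_i\in\widehat\Lambda$ and the $\rho_i\in\mathbb Z[\pi]^S$ are relations among the generators of $J$. Replacing the $\lambda_i$ by sufficiently long finite truncations gives a relation $e_s-b_s$, with $b_s$ supported on $\{\xi<0\}$. This is (ii).

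Assume (ii). By left translation, the ends of each edge of $\Gamma_r(H)$ lie in one component of $\Gamma_{r-\varepsilon}(H)$. So all the graphs $\Gamma_r(H)$ have the same components. Their union is connected, which gives (iii). Clearly (iii) implies (ii).

Finally, if $\xi(H)=0$, then the cosets with large $\xi$-value are isolated vertices of $\Gamma_0(H)$. ∎

Recall that $-\xi\in\Sigma^1(\pi)$ means that $\{\xi\le0\}$ spans a connected subgraph of the Cayley graph. This does not depend on $S$.

**Lemma 2.3.** *$\nu(\xi)=0$ if and only if $-\xi\in\Sigma^1(\pi)$.*

*Proof.* Let $H=\langle t\rangle$ with $\xi(t)\ne0$, and take $t\in S$. Every coset of $H$ meets $\{\xi\le0\}$. So if this set spans a connected subgraph, then $\Gamma_0(H)$ is connected, and translation gives 2.2(iii).

Conversely, let $H$ be $\xi$-full, and put $r=-\max_{s\in S}|\xi(s)|$. Any two elements of $\{\xi\le0\}$ are joined by a path made of powers of $t$ and of edges $(g,gs)$ with $\xi(g)\le r$. These edges lie in $\{\xi\le0\}$. So do the segments given by powers of $t$, since $\xi$ is monotone along them. ∎

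## 3. The lower bound

Part (i) of the Main Theorem follows by applying the next result to $\omega$ and $-\omega$.

**Proposition 3.1.** *A Morse form $\omega$ in the class $\xi\neq 0$ on a closed connected manifold $M$ has $c_1(\omega)\ge\nu(\xi)$.*

*Proof.* Lift a Riemannian metric to the universal cover $\widetilde M$, and fix $x_0\in\widetilde M$. Let $F$ be the primitive of $\omega$ with $F(gx_0)=\xi(g)$, let $K$ be a Lipschitz constant for $F$, and put $U_r=\{F<r\}$.

Choose $R$ so that the orbit of $x_0$ is $R$-dense. Call $g$ a *label* of $x$ if $d(x,gx_0)\le R$. We use the generating set
$$S=\{g: d(x_0,gx_0)\le2R+1\}.$$
Put $r_0=-1-KR$. Every label of a point of $U_{r_0}$ satisfies $\xi<-1$.

Choose $t\in\pi$ with $\xi(t)\ne0$ such that $tx_0$ and all $stx_0$ $(s\in S)$ lie in $U_{r_0}$. Choose $D>r_0$ so that $tx_0$ is joined to each $stx_0$ by a path in $U_D$.

Cover $M$ by finitely many open coordinate boxes, on each of which $F$ varies by less than 1. Each box is either a cube on which $F$ is a coordinate, or a Morse chart
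$$\{|u|<\rho,\ |w|<\rho\},\qquad F=\text{const}-|u|^2+|w|^2.$$
If $N$ is a lift of a box, then $N\cap U_r$ is empty or connected, with one exception. For a zero of index 1 it may have two components, each meeting one half of the descending axis.

*The subgroup.* Let $P\subset\widetilde M$ be the set of local minima of $F$. Choose labels $g_p$ for the points $p\in P$, equivariantly.

For each zero of index 1, choose a lift $q$ and two paths $\ell_q^\pm$ which leave $q$ along the two halves of the descending axis, and along which $F$ decreases. Continue each path until it ends in $P$ or has descended by $D+1-r_0$. Such paths are obtained by following the negative gradient, restarting downwards at any zero of positive index.

Let $g_q^\pm$ be labels of the two endpoints, using the chosen label at a point of $P$. Define
$$H=\big\langle\, t,\ (g_q^+)^{-1}g_q^-\ \text{for all }q\,\big\rangle.$$
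This group has $c_1(\omega)+1$ generators, so it suffices to prove that it is $\xi$-full.

For $x\in U_{r_0}\cup P$, let $\kappa(x)$ be the component of $\Gamma_{-1}(H)$ containing $gH$. Here $g$ is any label of $x$ if $x\in U_{r_0}$, and $g=g_x$ if $x\in P$. Labels of points at distance at most 1 differ on the right by an element of $S$. Hence $\kappa$ is well defined, and locally constant on $U_{r_0}$.

We shall extend $\kappa$ so that it is locally constant on $U_D$. Then $\kappa(tx_0)=\kappa(stx_0)$. So $H=tH$ and $sH=stH$ lie in one component of $\Gamma_{-1}(H)$, and Proposition 2.2 finishes the proof.

*The extension.* Choose $\delta>0$ so that every open $\delta$-ball lies in a lifted box. By compactness of $M$ there is $\varepsilon>0$ such that the closed $\delta/2$-ball about any point $x$ contains either a point of $P$ or a point $y$ with $F(y)\le F(x)-\varepsilon$.

Suppose that $r_0\le r\le D$, and that $\kappa$ has been extended to $U_r\cup P$ and is locally constant on $U_r$. We claim that $\kappa$ is constant on $N\cap(U_r\cup P)$ for every lifted box $N$.

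If $N$ is centred at $p\in P$, this set is $\{p\}$ or a ball containing $p$. Otherwise the only case to check is that $N$ is centred at a translate $hq$ of one of the chosen zeros of index 1, and $N\cap U_r$ has two components. Then $F(hq)<D+1$, so the paths $h\ell_q^\pm$ join these components, inside $U_r$, to points of $U_{r_0}\cup P$. The two values of $\kappa$ are therefore the components containing $hg_q^+H$ and $hg_q^-H$. These cosets are equal, which proves the claim.

For $x\in U_{r+\varepsilon}$, define $\kappa(x)$ to be the constant value of $\kappa$ on $B(x,\delta)\cap(U_r\cup P)$. This extends $\kappa$. The intersection contains a point within $\delta/2$ of $x$, and the same point serves for all points near $x$. So the extension is locally constant. Finitely many steps reach $U_D$. ∎

## 4. The handle decomposition

We now show that prescribed null-homotopic links become attaching links of 2-handles after blowing up.

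Take a handle decomposition of $X$ with one 0-handle and one 4-handle, and write
$$X=X_1\cup_Y Z\cup_{Y'}X_3.$$
Here $X_1$ is the union of the 0- and 1-handles, $X_3$ is the union of the 3- and 4-handles, and $Z$ is the cobordism formed by the 2-handles. The inclusion induces $\pi_1(Z)\cong\pi$. The *trace* of a framed link in $Y$ is the cobordism obtained by attaching 2-handles to $Y\times[0,1]$ along it.

**4.1. Attaching Lemma.** *Let $\gamma\subset Y$ and $\gamma'\subset Y'$ be links with $m$ and $m'$ components, all null-homotopic in $X$. Suppose that either*

*(a) $E=\overline{\mathbb{CP}}{}^2$ or $\mathbb{CP}^2$, and $k$ is sufficiently large; or*

*(b) $E=S^2\times S^2$, and $k\ge m+m'$.*

*Then there is a decomposition*
$$X\#kE=X_1\cup T\cup Z^*\cup T'\cup X_3,$$
*compatible with the identification of the fundamental group with $\pi$. Here $T$ is a trace of $\gamma$, the cobordism $T'$ is a trace of $\gamma'$ turned upside down, and $Z^*$ consists of 2-handles.*

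*Proof.* Extra summands $E$ contribute only 2-handles to $Z^*$. So it suffices to find one $k$ in case (a), and to treat $k=m+m'$ in case (b).

(a) Let $L\subset Y$ be the attaching link of $Z$. A connected sum with $E$ adds a 2-handle along a small unknot with framing $\pm1$, the sign being fixed by $E$. Add $m$ such handles $p_1,\dots,p_m$.

Each component $\gamma_i$ is homotopic in $Y$ to a product of conjugates of components of $L$ and their inverses. By sliding $p_i$ over the handles of $L$ along suitable bands, we make its attaching circle homotopic to $\gamma_i$. The link formed by the $p_i$ can then be carried to $\gamma$ by ambient isotopies and finitely many crossing changes. The ambient isotopies carry all other attaching circles along.

To perform a crossing change, take another connected sum with $E$, and slide each of the two strands once over the new handle. On the link formed by the $p_i$, this inserts a full twist in the two strands, whose handedness is fixed by $E$. A crossing is a right-handed half twist about one of its two axes in the plane of projection, and a left-handed half twist about the other. For one choice of axis, the full twist therefore changes the crossing.

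We obtain $Z\#k_1E=T\cup Z''$, where $T$ is formed by the $p_i$ and $Z''$ by the other 2-handles.

We next check that $\pi_1(Z'')\to\pi$ is an isomorphism. When $p_i$ was introduced, its belt circle was an unknot in a ball in $Y'$. Sliding $p_i$ over a handle $p$ amounts dually to sliding the dual of $p$ over the dual of $p_i$, so it does not change the belt circle of $p_i$. No handle was slid over any $p_i$. The belt circles of the $p_i$ are thus null-homotopic in $Y'$, and hence in $Z''$. Read from the top, $T\cup Z''$ is obtained from $Z''$ by attaching 2-handles along these circles. This does not change the fundamental group.

It follows that the components of $\gamma'$ are null-homotopic in $Z''$. Apply the same construction to $Z''$, turned upside down, and to $\gamma'$. This leaves $T$ untouched and gives $Z''\#k_2E=Z^*\cup T'$.

(b) The double $T\cup\overline T$ of a trace along its upper boundary is the result of surgery on $Y\times[0,1]$ along $\gamma\times\{\tfrac12\}$. Insert this double at $Y$, and insert the corresponding double for $\gamma'$ at $Y'$. The resulting manifold has the required decomposition, and is obtained from $X$ by surgery on $m+m'$ disjoint null-homotopic circles.

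In dimension 4 these circles are simultaneously isotopic to small standard circles. On each of them, one of the two normal framings gives a summand $S^2\times S^2$. Both normal framings are induced by framings in $Y$ or $Y'$, so we can choose the traces to obtain $X\#(m+m')(S^2\times S^2)$. ∎

## 5. The Morse form

We use Morse's cancellation theorem in the following local form, proved in [Lau]. Write $W^-$ and $W^+$ for descending and ascending manifolds.

**Theorem 5.1.** *Let $F$ be a Morse function with a gradient-like vector field, and let $p,q$ be critical points of indices $i+1,i$. Suppose that $W^-(p)$ and $W^+(q)$ meet transversely in a single trajectory, and that all other descending trajectories from $p$ cross some fixed level $c<F(q)$. Let $\Delta$ be the closure of $W^-(p)\cap\{F\ge c\}$. Then $p$ and $q$ can be removed, without creating critical points, by changing $F$ in an arbitrarily small neighbourhood of $\Delta$.*

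The hypotheses and the conclusion concern only a neighbourhood of $\Delta$. So the theorem applies to a primitive of a Morse form on the universal cover, provided that $\Delta$ is compact and projects injectively. The form then changes by an exact form.

*Proof of (ii) and (iii) of the Main Theorem.* Cancel any extra 0- and 4-handles of $X$. Let $S$ and $S'$ be the remaining sets of 1-handles and 3-handles. After choosing lifts of the 0-handle and the 4-handle, we regard each as a generating family of $\pi$.

*Step 1: the relations.* Choose a family $A$ of $\nu(\xi)+1$ elements generating a $\xi$-full subgroup. By Proposition 2.2, some $t\in A$ has $\xi(t)\ne0$.

For each $x\in A$, introduce a cancelling pair of a 1-handle and a 2-handle. Let the 2-handle pass once over the new 1-handle and then follow a word for $x^{-1}$ in $S$. The new 1-handle represents $x$.

The lifted 1-skeleton is now the Cayley graph of $\pi$ on $S\sqcup A$. Write $e(g,x)$ for its edge from $g$ to $gx$. By Proposition 2.2(iii), for each $s\in S$ there is a closed edge path $\rho_s$ which begins with $e(1,s)$, and whose other edges have the form

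$$e(g,x)\ \text{ with }x\in A,\qquad\text{or}\qquad e(g,s_1)\ \text{ with }s_1\in S,\ \xi(g)\le-1.\tag{2}$$

Choose disjoint knots $\gamma_s\subset Y$ which cross the belt spheres of the 1-handles transversely, in the order prescribed by $\rho_s$. They are null-homotopic in $X$.

Do the same for $-\xi$ and the dual handle decomposition. This gives a family $A'$ of $\nu(-\xi)+1$ new 3-handles, and knots $\gamma'_{s'}\subset Y'$ for $s'\in S'$. Apply Lemma 4.1 to these two links, and put $M=X\#kE$. In case (b) we need only $k\ge|S|+|S'|$, a condition independent of $\xi$.

*Step 2: a Morse form.* Choose a Morse function $h:M\to\mathbb R$ and a gradient-like field $v$ realizing the resulting decomposition, with the following critical values:

| handles | 0-handle | $A$ | $S$ | $T$ | $Z^*$ | $T'$ | $S'$ | $A'$ | 4-handle |
|---|---|---|---|---|---|---|---|---|---|
| value of $h$ | $-3$ | $-2$ | $-1$ | $-\frac12$ | in $(-\frac12,\frac12)$ | $\frac12$ | $1$ | $2$ | $3$ |

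Choose a closed form $\theta$ in the class $\xi$ which vanishes near the critical points. By adding an exact form, we may prescribe the values of its primitive $\varphi$ at one lift of each critical point. Arrange that $\varphi=\xi(g)$ at the vertex $g$ and at the critical point of each edge $e(g,x)$, and likewise on the dual Cayley graph.

For large $C>0$, the form
$$\omega=\theta+C\,dh$$
is a Morse form in the class $\xi$. It has the same zeros and indices as $dh$, and $v$ is gradient-like for it. Its primitive is $F=\varphi+Ch$.

*Step 3: cancellation.* Fix $s\in S$. Let $q_s$ be the critical point of $e(1,s)$, so that $F(q_s)=-C$. Let $p_s$ be the lift of the critical point of the 2-handle on $\gamma_s$ whose attaching circle follows $\rho_s$.

Exactly one descending trajectory from $p_s$ ends at $q_s$, and it is transverse. By (2), every other one ends at a point of one of three kinds:

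- the critical point of an $S$-edge, where $F\le-C-1$;
- the critical point of an $A$-edge, where $F=\xi(g)-2C$;
- a vertex, where $F=\xi(g)-3C$.

The elements $g$ which occur form a finite set independent of $C$. For large $C$, the pair $(p_s,q_s)$ therefore satisfies the hypotheses of Theorem 5.1 with $c=-C-\frac12$. The associated set $\Delta_s$ is compact and lies in $W^-(p_s)\cup W^-(q_s)$.

Next let $q_t$ be the critical point of $e(1,t)$. Its two descending trajectories end at the vertices $1$ and $t$, where $F$ takes different values since $\xi(t)\ne0$. Pair $q_t$ with the higher vertex, and take $c$ between the two values. The associated set $\Delta_t$ is a compact arc, contained in the union of $W^-(q_t)$ and that vertex.

A descending manifold in $\widetilde M$ projects injectively to $M$, and descending manifolds of distinct zeros in $M$ are disjoint. So the sets $\Delta_s$ and $\Delta_t$ project injectively onto pairwise disjoint compact subsets of $\{h\le-\frac12\}$. The same argument for $-\omega$ gives pairwise disjoint compact sets in $\{h\ge\frac12\}$. We may therefore carry out all the cancellations at once, in disjoint neighbourhoods.

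The resulting form lies in the class $\xi$ and has no zeros of index 0 or 4. Its zeros of index 1 correspond to $A\setminus\{t\}$, so there are $\nu(\xi)$ of them. Likewise it has $\nu(-\xi)$ zeros of index 3. The formula for $\mathcal{MN}(M,\xi)$ follows from (1) and from part (i) applied to $M$. This proves (ii), and also (iii) for the trivial cover.

A connected $d$-fold cover of $X\#k(S^2\times S^2)$ has the form $X'\#dk(S^2\times S^2)$, where $X'$ is a $d$-fold cover of $X$. The manifold $X'$ has a handle decomposition with $da$ 1-handles and $db$ 3-handles. Since $dk\ge da+db$, the case already proved applies to $X'$. ∎

## 6. Kähler surfaces

We now prove Corollary 3. Call a holomorphic map $f:X\to C$ with connected fibres onto a curve of genus $g\ge1$ a *pencil*. The multiplicity of a fibre is the greatest common divisor of the multiplicities of its components. We use three known results.

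1. If $\xi\ne0$ is not pulled back by a pencil, then $\pm\xi\in\Sigma^1(\pi)$ (Delzant [D]).
2. A pencil with multiple fibres of multiplicities $m_1,\dots,m_r$ induces a surjection, with finitely generated kernel $N$, from $\pi$ onto the orbifold group
$$Q=\Big\langle a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_r\ \Big|\ x_j^{m_j},\ \prod_i[a_i,b_i]\prod_jx_j\Big\rangle$$
(see [CKO]).
3. For $g\ge1$, a group with this presentation needs at least $2g+r-1$ generators [PRZ].

By the first result, Lemma 2.3 and the Main Theorem, it remains to prove the following.

**Proposition 6.1.** *If $\xi\ne0$ is pulled back by a pencil as above, then $\nu(\xi)=2g-2+r$.*

*Proof.* Some pair $\{a_i,b_i\}$ contains an element $t$ with $\xi(t)\ne0$. Let $u$ be the other element of the pair. Lift the displayed generators to $\pi$, and let $S$ consist of these lifts together with finitely many generators of $N$. Let $H$ be generated by the $2g+r-1$ lifts other than $u$. We show that $H$ is $\xi$-full.

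For $y\in\pi$ and $n\in N$ we have
$$ynH=yt^j(t^{-j}nt^j)H.$$
Choose $j$ so that $\xi(yt^j)$ is very negative, and write $t^{-j}nt^j$ in the generators of $N$. This shows that $yH$ and $ynH$ lie in one component of $\Gamma_c(H)$, for every $c$.

The long relator of $Q$ holds in $\pi$ up to an element of $N$. It contains exactly two $u$-edges, and their heights differ by $|\xi(t)|$. Translate it so that the higher edge is the one from $1$ to $u$. Then $H$ and $uH$ lie in one component of $\Gamma_{-|\xi(t)|}(H)$. By Proposition 2.2, $H$ is $\xi$-full, so $\nu(\xi)\le2g-2+r$.

For the reverse inequality, take the form given by part (ii) of the Main Theorem on a blow-up $M$. Add a small closed form vanishing near its zeros, and rescale. In this way we obtain a circle-valued Morse function with $\nu(\xi)$ critical points of index 1, whose class is primitive and is still pulled back from $C$.

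The associated $d$-fold cyclic cover is obtained from a collar on a fixed regular level by attaching $d$ copies of each handle and gluing the ends. Its fundamental group is thus generated by $d\,\nu(\xi)+D_0$ elements, with $D_0$ independent of $d$. This group maps onto an orbifold group of genus $d(g-1)+1$ with $dr$ cone points. The third result gives
$$d\,\nu(\xi)+D_0\ \ge\ d(2g-2+r)+1.$$
Letting $d\to\infty$ completes the proof. ∎

## References

[BGGL] J.-F. Barraud, A. Gadbled, R. Golovko, H. V. Lê, *A Novikov fundamental group*, arXiv:1710.10353.

[BM] L. Battista, B. Martelli, *Hyperbolic 4-manifolds with perfect circle-valued Morse functions*, arXiv:2009.04997.

[BNS] R. Bieri, W. Neumann, R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987).

[CKO] F. Catanese, J. Keum, K. Oguiso, *Some remarks on the universal cover of an open K3 surface*, Math. Ann. 325 (2003).

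[CS] S. Cappell, J. Shaneson, *On four dimensional surgery and applications*, Comment. Math. Helv. 46 (1971).

[CT] D. Cooper, S. Tillmann, *Complexity functions on 1-dimensional cohomology*, arXiv:1506.01793.

[D] T. Delzant, *L'invariant de Bieri–Neumann–Strebel des groupes fondamentaux des variétés kählériennes*, Math. Ann. 348 (2010).

[F1] M. Farber, *Exactness of the Novikov inequalities*, Funct. Anal. Appl. 19 (1985).

[F2] M. Farber, *Topology of closed one-forms*, Amer. Math. Soc., 2004.

[FR] M. Farber, A. Ranicki, *The Morse–Novikov theory of circle-valued functions and noncommutative localization*, arXiv:math/9812122.

[GS] R. Gompf, A. Stipsicz, *4-manifolds and Kirby calculus*, Amer. Math. Soc., 1999.

[K] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).

[L] F. Latour, *Existence de 1-formes fermées non singulières dans une classe de cohomologie de de Rham*, Publ. Math. IHÉS 80 (1994).

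[Lau] F. Laudenbach, *A proof of Morse's theorem about the cancellation of critical points*, C. R. Math. Acad. Sci. Paris 351 (2013).

[P] A. Pajitnov, *Surgery on the Novikov complex*, K-Theory 10 (1996).

[PRZ] N. Peczynski, G. Rosenberger, H. Zieschang, *Über Erzeugende ebener diskontinuierlicher Gruppen*, Invent. Math. 29 (1975).

[Si] J.-C. Sikorav, *Homologie de Novikov associée à une classe de cohomologie réelle de degré un*, Thèse d'État, Orsay, 1987.

[St] J. Stallings, *On fibering certain 3-manifolds*, in Topology of 3-manifolds and related topics, Prentice-Hall, 1962.

[V] A. Verjovsky, *Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids*, arXiv:2612.09805.
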